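\documentclass[11pt]{article}

\usepackage{amssymb,latexsym}
\usepackage{amsmath}
\usepackage{cite}

\title{Morita equivalence beyond formal star products:\\
  primitive quotients of enveloping algebras and\\ Cherednik algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\s}{\mathfrak{s}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Harm}{\mathcal{H}}
\newcommand{\bT}{\boldsymbol{T}}
\newcommand{\eu}{\mathrm{e}}
\newcommand{\End}{\mathsf{End}}
\newcommand{\Hom}{\mathsf{Hom}}
\newcommand{\Def}{\mathsf{Def}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\rk}{\operatorname{rk}}
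\newcommand{\pair}[2]{\langle #1, #2^\vee\rangle}
\newcommand{\Laur}{\CC(\!(t)\!)}

\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{remark}{Remark}
\newenvironment{proof}{\par\noindent{\sc Proof:}}{\hspace*{\fill}$\square$\par\medskip}

\numberwithin{equation}{section}

\begin{document}

\maketitle

\begin{abstract}
  The minimal primitive quotients $U_\lambda$ of the enveloping algebra
  of a complex semisimple Lie algebra are non-formal quantizations of the
  cotangent bundle of the flag manifold, with characteristic class
  $\lambda$. We classify them up to isomorphism, Morita equivalence and
  derived equivalence, for all semisimple Lie algebras and all $\lambda$.
  In particular, Dirac's integrality condition remains necessary for
  Morita equivalence when Planck's constant is a number. The proof
  deforms a given equivalence in the direction of $\lambda$ and compares
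  the indices of the deformed projective modules. For rational Cherednik
  algebras of type $A$ the same method solves the isomorphism problem and
  proves the integrality condition for all parameters.
\end{abstract}

\section{Introduction}

For formal star products the question which observable algebras have the
same representation theory has a geometric answer. On a symplectic
manifold two star products are Morita equivalent precisely if, up to a
symplectomorphism, their characteristic classes differ by the Chern class
of a line bundle \cite{BW02}. On a cotangent bundle this is Dirac's
condition on magnetic charges. Waldmann \cite{Wal} obtained the
equivalence bimodules from Fedosov's construction \cite{Fed}, and
Bursztyn, Dolgushev and Waldmann \cite{BDW} settled the Poisson case.

The necessity of Dirac's condition rests on the classical limit, in which
an equivalence bimodule becomes a line bundle. Once Planck's constant is
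a number, a bimodule has no classical limit and the argument is lost. The
basic examples of this situation come from a complex semisimple Lie
algebra $\g$ with flag manifold $X$. Quantizing the fiberwise polynomial
functions on $T^*X$ with a magnetic term of class
$\lambda \in H^2(X,\CC) = \h^*$ gives the quotient $U_\lambda$ of $U(\g)$
by a central character \cite{BB81}. The same algebras quantize the
coadjoint orbits of maximal dimension.

For $\g = \mathfrak{sl}_2$ they were classified up to isomorphism by
Dixmier \cite{Dix} in 1973, and up to Morita equivalence by Hodges
\cite{Hod92}, who used traces of projective modules. With the general
classification in view, the groups $K_0(U_\lambda)$ and their traces were
computed in \cite{Hod89,Pol,HP}, and Soergel \cite{Soe} found the
Hochschild cohomology for regular $\lambda$. To our knowledge the
classification itself has remained open. One difficulty is that the
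traces only form a subgroup of $\CC$, which is cyclic if $\lambda$ is
rational. For the same reason the classification of Cherednik algebras of
type $A$ by Berest, Etingof and Ginzburg \cite{BEG04} requires a
transcendental parameter. Further cases were obtained by Tikaradze
\cite{Tik} through reduction modulo primes.

The aim of this paper is a complete classification of the $U_\lambda$. We
show that, up to an isomorphism of root systems, two of them are
isomorphic if and only if their parameters agree. They are derived
equivalent if and only if the parameters differ by an integral class and
vanish on the same coroots. They are Morita equivalent if and only if, in
addition, their integer values on coroots have the same signs. No
compatibility with filtrations or with the adjoint action is assumed.

The idea is to bring a formal parameter back, this time in the direction
of $\lambda$. As in \cite{BW00,Wal}, a projective module deforms along
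with the algebra and induces a deformation of its endomorphisms. The
traces used by Hodges and in \cite{BEG04} then become polynomials instead
of numbers, and these polynomials are rigid enough to recover both the
root system and the class of $\lambda$.

In Section~2 we fix the notation and collect the results which we quote.
Section~3 deforms an equivalence, Section~4 computes the indices of
deformed projective modules, and Section~5 proves their rigidity. The
classification is Theorem~\ref{thm:main} in Section~6. Cherednik algebras
are treated in Section~7, and Section~8 lists some remaining questions.

\section{Preliminaries on the primitive quotients}

All homomorphisms and equivalences are $\CC$-linear. Let $\g$ be a
complex semisimple Lie algebra with Cartan subalgebra $\h$, roots
$R \supset R^+$, Weyl group $W$, weight lattice $P$ and coroot lattice
$Q^\vee$. Let $\rho$ be the half sum of the positive roots and $L(\nu)$
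the simple module of highest weight $\nu$. We identify the center $Z$ of
$U = U(\g)$ with $\CC[\h^*]^W$ in such a way that $z$ acts on
$L(\lambda-\rho)$ by $z(\lambda)$, and put
\begin{equation}
  U_\lambda = U \big/ \big(z - z(\lambda) : z \in Z\big).
\end{equation}
A root $\alpha$ is \emph{integral} for $\lambda$ if
$\pair{\lambda}{\alpha} \in \ZZ$, and \emph{singular} if
$\pair{\lambda}{\alpha} = 0$. We call $\lambda$ \emph{regular} if it has
no singular roots, and \emph{dominant} if $\pair{\lambda}{\alpha} \ge 0$
for all its positive integral roots. Objects belonging to a second Lie
algebra $\g'$ carry a prime.

For $\nu \in P$ let $\LL_\nu$ be the line bundle on the flag manifold
$X$, normalized by $\Gamma(\LL_\nu) = L(\nu)$ for dominant $\nu$. These
bundles generate the group $K(X)$. Let $\D_\lambda$ be the sheaves of
twisted differential operators, with $\D_\rho = \D_X$ and
$\D_{\lambda+\nu} = \LL_\nu \otimes \D_\lambda \otimes \LL_{-\nu}$. We
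shall use the following facts.
\begin{enumerate}
\item[(a)] As a module over $Z$ and for the adjoint action,
  $U \cong M \otimes Z$, where $M$ is a direct sum of finite-dimensional
  simple modules $E$, each with multiplicity $\dim E^\h$. Every
  $U_\lambda$ is a Noetherian domain \cite{Kos63}.
\item[(b)] If $\lambda$ has no integral roots, then $U_\lambda$ is simple
  \cite{BG}. This also holds over $\Laur$, whose algebraic closure is
  isomorphic to $\CC$.
\item[(c)] One has $R\Gamma(\D_\lambda) = U_\lambda$ for all $\lambda$.
  For dominant $\lambda$ the functor $\Gamma$ is exact on quasi-coherent
  $\D_\lambda$-modules \cite{BB81}.
\item[(d)] For regular dominant $\lambda$ the algebra $U_\lambda$ has
  finite global dimension \cite{HS}, and
  $\mathcal{E} \mapsto \Gamma(\D_\lambda \otimes \mathcal{E})$ induces an
  isomorphism $K(X) \to K_0(U_\lambda)$ \cite{Hod89}.
\end{enumerate}

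Next we introduce the polynomials which will appear as indices. Let
\begin{equation}
  \Delta(\xi) = \prod_{\alpha \in R^+}
  \frac{\pair{\xi}{\alpha}}{\pair{\rho}{\alpha}}
  \quad\textrm{and}\quad
  \Lambda = \sum_{\nu \in P} \ZZ\, \Delta(\,\cdot + \nu).
\end{equation}
Since $P$ is Zariski dense, the complex span $\Harm$ of $\Lambda$ is the
span of all derivatives of $\Delta$. No non-zero directional derivative
annihilates $\Delta$. Hence every $f \in \Harm$ has a unique expansion
\begin{equation}
  f = r(f)\, \Delta + \partial_{c(f)} \Delta
  + \textrm{terms of lower degree}
\end{equation}
with $r(f) \in \CC$ and $c(f) \in \h^*$. For $f = \Delta(\,\cdot+\nu)$ we
have $r(f) = 1$ and $c(f) = \nu$.

\begin{lemma}
  \label{lem:lattice}
  The group $\Lambda$ is a lattice in $\Harm$. Its elements of degree at
  most one form the group $\ZZ \oplus Q^\vee$.
\end{lemma}
\begin{proof}
  For $\xi \in P$ we have $\Delta(\xi) = \chi(X,\LL_{\xi-\rho})$. Thus
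  the elements of $\Lambda$ take integer values on $P$, which gives the
  first claim and one inclusion. Moreover, $\Lambda$ contains
  $\xi \mapsto \chi(X,\mathcal{E}\otimes\LL_{\xi-\rho})$ for every
  $\mathcal{E} \in K(X)$. A point gives $1$, and the Schubert curve of a
  simple root $\alpha$ gives $\pair{\xi}{\alpha}$.
\end{proof}

An \emph{arc at $\lambda$} is an element $x \in \h^*[[t]]$ with
$x(0) = \lambda$. It is \emph{generic} if no non-zero polynomial with
rational coefficients, with respect to $P$, vanishes on $x$. An arc makes
$\CC[[t]]$ a $Z$-algebra, and we define
\begin{equation}
  \A_x = \textrm{the $t$-adic completion of } U \otimes_Z \CC[[t]],
  \qquad
  \B_x = \A_x[t^{-1}].
\end{equation}
By (a), $\A_x \cong M[[t]]$ is a formal deformation of $U_\lambda$, and
both algebras are Noetherian domains. The \emph{rank} $\rk$ of a module
is its dimension over the skew field of fractions.

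We have $U = Z \oplus [U,U]$, because $[U,U] = [\g,U]$. The projection
onto $Z$ induces a trace $\tr : \A_x \to \CC[[t]]$ with $\tr(1) = 1$, and
every $\CC[[t]]$-linear trace $\A_x \to \CC[[t]]$ is a multiple of it. We
use the normalization
\begin{equation}
  \Tr = \Delta(x) \tr
\end{equation}
and extend $\Tr$ to matrices over $\B_x$ and to $K_0(\B_x)$.

\begin{lemma}
  \label{lem:simple}
  If $x$ is generic, then $\B_x$ is simple.
\end{lemma}
\begin{proof}
  Let $J \ne 0$ be an ideal of $\A_x$. It is closed, as $\A_x$ is
  Noetherian and complete. The projections onto the isotypic components
  of the adjoint action preserve $J$ modulo every power of $t$, so they
  preserve $J$. The isotypic components of $M$ are finite-dimensional,
  whence $J$ meets $U \otimes_Z \CC[[t]]$ non-trivially. By (b) the
  algebra $U \otimes_Z \Laur$ is simple. Thus $J$ contains a power of
  $t$.
\end{proof}

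\section{The deformation of an equivalence}

Let $S = \CC[[s_1,\ldots,s_k]]$. A \emph{deformation} of an algebra $A$
over $S$ is an $S$-algebra structure on $A[[s_1,\ldots,s_k]]$ which
reduces to the product of $A$. We write $\Def_A(S)$ for the set of
deformations up to isomorphisms reducing to the identity. The completion
$\hat{Z}_\lambda$ of $Z$ at $\lambda$ is a power series ring of this
kind.

\begin{lemma}
  \label{lem:universal}
  Every deformation of $U_\lambda$ over $S$ is isomorphic to the
  completion of $U \otimes_Z S$ for a unique local homomorphism
  $\hat{Z}_\lambda \to S$.
\end{lemma}
\begin{proof}
  By (a) and Whitehead's lemmas,
  $H^1(\g,U_\lambda) = 0 = H^2(\g,U_\lambda)$ for the adjoint action.
  Hence $\g \to U_\lambda$ lifts, order by order, to a Lie homomorphism
  into the deformation $\A$, and two lifts are conjugate by a unit of
  $\A$. Since $(U_\lambda)^\g = \CC$, induction on the order shows that
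  the centralizer of $\g$ in $\A$ is $S$. So $U \to \A$ restricts to a
  homomorphism $Z \to S$ which does not depend on the lift. The induced
  map from the completion of $U \otimes_Z S$ to $\A$ reduces to the
  identity and is therefore an isomorphism.
\end{proof}

By Rickard's theorem \cite{Ric89}, two algebras $A$ and $A'$ are derived
equivalent if and only if $A' \cong \End(T)$ for a \emph{tilting complex}
$T$. This is a bounded complex of finitely generated projective right
$A$-modules which generates the perfect complexes as a thick subcategory
and satisfies $\Hom(T,T[i]) = 0$ for $i \ne 0$. Here morphisms are taken
up to homotopy. A Morita equivalence is the case where $T$ is a
progenerator in degree zero, and an isomorphism is the case $T = A$. The
next lemma is known in other settings \cite{Ric91,BW00}, and we include
the argument.

\begin{lemma}
  \label{lem:tilting}
  Let $\A$ be a deformation of $A$. Then $T$ lifts to a complex $\bT$ of
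  finitely generated projective $\A$-modules, uniquely up to isomorphism.
  The lift is a tilting complex and $\End(\bT)$ is a deformation of $A'$.
  This gives a bijection $\Def_A(S) \to \Def_{A'}(S)$ which is natural in
  $S$.
\end{lemma}
\begin{proof}
  Idempotents lift uniquely up to conjugation, so the terms of $T$ lift.
  The differential lifts order by order since $\Hom(T,T[2]) = 0$, and
  uniquely up to isomorphism since $\Hom(T,T[1]) = 0$. The endomorphism
  complex of $\bT$ is a formal perturbation of that of $T$, whose
  cohomology is $A'$ in degree zero. By the perturbation lemma its
  cohomology is a deformation $\A'$ of $A'$, again in degree zero. All
  this is natural in $S$.

  Now $\bT$ defines a fully faithful functor from perfect
  $\A'$-complexes onto the thick subcategory generated by $\bT$, and this
  functor commutes with reduction. Let $T'$ be the tilting complex over
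  $A'$ which corresponds to $A$. The image of its lift $\bT'$ reduces to
  $A$ up to homotopy, so it is isomorphic to $\A$. Hence $\bT$ generates
  and $\End(\bT') \cong \A$. Thus the map defined by $T'$ is a left
  inverse of the map defined by $T$, and by symmetry it is an inverse.
\end{proof}

\begin{theorem}
  \label{thm:arcs}
  Let $T$ be a tilting complex over $U_\lambda$ with
  $\End(T) \cong U'_\mu$. Then there are generic arcs $x$ at $\lambda$
  and $y$ at $\mu$ such that the lift $\bT$ to $\A_x$ satisfies
  $\End(\bT) \cong \A'_y$.
\end{theorem}
\begin{proof}
  By Lemmas~\ref{lem:universal} and \ref{lem:tilting} the bijection of
  deformations is induced by an isomorphism
  $\kappa : \hat{Z}'_\mu \to \hat{Z}_\lambda$. We view $\hat{Z}_\lambda$
  inside the ring of formal power series on $\h^*$ at $\lambda$. Let $q$
  and $q'$ run through the non-zero rational polynomials on $\h^*$ and
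  $\h'^*$. Then the elements $q$ and
  $\kappa(\prod_{w \in W'} q' \circ w)$ form a countable set of non-zero
  power series. So there is $\xi \in \h^*$ such that none of them
  vanishes on $x = \lambda + t\xi$.

  The deformation $\End(\bT)$ belongs to the homomorphism
  $Z' \to \CC[[t]]$, $z \mapsto \kappa(z)(x)$. As $\CC[\h'^*]$ is finite
  over $Z'$, Puiseux's theorem shows that this is the evaluation at an
  arc $y$, after replacing $t$ by a power of $t$. Applying an element of
  $W'$ we get $y(0) = \mu$. Both arcs are generic by the choice of $\xi$.
\end{proof}

\section{The index of a deformed projective module}

The modules which play the role of deformed line bundles come from
Kostant's decomposition of tensor products \cite{Kos75}. For a
finite-dimensional $\g$-module $V$ let $\delta : U \to \End(V) \otimes U$
be the diagonal action. We say that a weight $\nu$ of $V$ is
\emph{isolated at $\lambda$} if it has multiplicity one and
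$\lambda + \nu' \notin W(\lambda+\nu)$ for all other weights $\nu'$ of
$V$.

\begin{lemma}
  \label{lem:idempotent}
  Let $x$ be an arc at $\lambda$ and let $\nu$ be isolated at $\lambda$.
  Then there is an idempotent $e \in \End(V) \otimes \A_x$ with
  \begin{equation}
    \label{eq:corner}
    e \big(\End(V) \otimes \A_x\big) e \cong \A_{x+\nu},
    \qquad
    \rk e = 1,
    \qquad
    \Tr e = \Delta(x+\nu).
  \end{equation}
  Its reduction $e_0$ at $t = 0$ satisfies
  $e_0 (V \otimes \M) \cong \LL_\nu \otimes \M$, naturally in the
  $\D_\lambda$-module $\M$.
\end{lemma}
\begin{proof}
  Choose $z \in Z$ with $z(\lambda+\nu) \ne z(\lambda+\nu')$ for all
  weights $\nu' \ne \nu$ of $V$, and put
  \begin{equation}
    \label{eq:e}
    e(\xi) = \prod_{\nu' \ne \nu}
    \frac{\delta(z) - z(\xi+\nu')}{z(\xi+\nu) - z(\xi+\nu')}
    \in \End(V) \otimes U \otimes_Z \mathcal{O}.
  \end{equation}
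  Here $\mathcal{O}$ is $\CC[\h^*]$ with the denominators inverted.

  Identities in this algebra can be tested on the modules
  $V \otimes L(\xi-\rho)$ with $\xi \in P$ dominant and far from the
  walls. Indeed, such $\xi$ are Zariski dense. Moreover, an element
  involves only finitely many isotypic components of $M$, and on these
  the surjection $M \to \End(L(\xi-\rho))$ is injective, since for such
  $\xi$ the multiplicities agree. On $V \otimes L(\xi-\rho)$ the element
  $e(\xi)$ is the projection onto the summand $L(\xi+\nu-\rho)$, while
  $\tr$ is the normalized trace of $L(\xi-\rho)$. So $e(\xi)$ is an
  idempotent commuting with $\delta(U)$, every $z' \in Z$ acts on it by
  $z'(\xi+\nu)$, and $\Delta(\xi) \tr e(\xi) = \Delta(\xi+\nu)$. We put
  $e = e(x)$ and obtain a homomorphism from $\A_{x+\nu}$ to the corner in
  \eqref{eq:corner}.

  The trivial bundle $V \otimes \mathcal{O}_X$ has an equivariant
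  filtration whose quotients are the $\LL_{\nu'}$, with $\nu'$ running
  through the weights of $V$. So $V \otimes \M$ is filtered by the
  $\LL_{\nu'} \otimes \M$, on which $\delta(z)$ acts by
  $z(\lambda+\nu')$. This gives the last claim. For $\M = \D_\lambda$ it
  identifies the corner at $t = 0$ with the endomorphisms of the right
  $\D_\lambda$-module $\LL_\nu \otimes \D_\lambda$, that is, with
  $\Gamma(\D_{\lambda+\nu}) = U_{\lambda+\nu}$. Hence our homomorphism is
  an isomorphism modulo $t$, and thus an isomorphism. Finally, $e$ has
  rank one because its corner is a domain.
\end{proof}

Since $\A_{wx} = \A_x$ for $w \in W$, we assume for the rest of this
section that $\operatorname{Re}\lambda$ lies in the closed positive
chamber. The following theorem is an analog of Fedosov's index theorem.
For the traces of the undeformed modules see \cite{Pol}.

\begin{theorem}
  \label{thm:index}
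  Let $x$ be a generic arc at $\lambda$. For every $m \in K_0(\B_x)$
  there is a unique $f \in \Lambda$, the \emph{index} of $m$, with
  $\Tr m = f(x)$. One has $\rk m = r(f)$, and every $f \in \Lambda$ is an
  index.
\end{theorem}
\begin{proof}
  Uniqueness holds because $x$ is generic. Fix $\nu_1,\ldots,\nu_k \in P$
  such that the $\LL_{-\nu_i}$ generate the group $K(X)$, and let $V_i$
  be the simple module with extremal weight $\nu_i$. Call $\lambda$
  \emph{deep} if $\operatorname{Re}\lambda$ and all
  $\operatorname{Re}\lambda + \nu'$, for $\nu'$ a weight of some $V_i$,
  lie in the open positive chamber.

  Let $\lambda$ be deep. Then each $\nu_i$ is isolated at $\lambda$, and
  Lemma~\ref{lem:idempotent} gives idempotents $e_i$ of rank one and
  trace $\Delta(x+\nu_i)$. At $t = 0$ the left module defined by $e_i$ is
  $\Gamma(\D_\lambda \otimes \LL_{-\nu_i})$. By (d) the $e_i$ therefore
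  generate $K_0(\A_x) = K_0(U_\lambda)$. As $t$ is a central non-zero
  divisor in the Jacobson radical, the Noetherian ring $\A_x$ inherits
  finite global dimension from $U_\lambda$. So
  $K_0(\A_x) \to K_0(\B_x)$ is onto. The $\LL_{\nu_i}$ generate $K(X)$ as
  well, whence the $\Delta(\,\cdot+\nu_i)$ generate $\Lambda$. This
  proves the theorem for deep $\lambda$.

  In general, choose $n$ such that $\lambda + n\rho$ is deep. The lowest
  weight $-n\rho$ of $V = L(n\rho)$ is isolated at $\lambda + n\rho$.
  Indeed, for any other weight $\nu'$ the vector $\beta = n\rho + \nu'$
  is a non-zero sum of positive roots, so that
  $|\operatorname{Re}\lambda + \beta| > |\operatorname{Re}\lambda|$.
  Lemma~\ref{lem:idempotent} gives
  \begin{equation}
    \label{eq:shift}
    \A_x \cong e \big(\End(V) \otimes \A_{x+n\rho}\big) e .
  \end{equation}
  By Lemma~\ref{lem:simple} this induces an isomorphism
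  $K_0(\B_x) \to K_0(\B_{x+n\rho})$. It preserves ranks since
  $\rk e = 1$. It preserves $\Tr$ since the trace is unique up to a
  factor and $\Tr e = \Delta(x)$. Finally, $\Lambda$ and $r$ are
  invariant under translation by $n\rho$.
\end{proof}

The index of a projective $U_\lambda$-module, or of a tilting complex, is
by definition the index of its lift to $\A_x$. For modules it obeys a
positivity condition.

\begin{lemma}
  \label{lem:positive}
  Let $\alpha$ be a positive integral root for $\lambda$. There are a
  skew field $D$ and a $(U_\lambda,D)$-bimodule $F$ such that every
  finitely generated projective right $U_\lambda$-module $T$ of index $f$
  satisfies
  \begin{equation}
    \label{eq:positive}
    \dim_D (T \otimes_{U_\lambda} F)
    = \pair{r(f)\lambda + c(f)}{\alpha}.
  \end{equation}
\end{lemma}
\begin{proof}
  Choose $w \in W$ such that $\beta = w\alpha$ is simple. Let
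  $\mathfrak{p}$ be the parabolic subalgebra spanned by the negative
  Borel subalgebra and the root space of $\beta$, and let $\Omega$ be the
  open cell of the corresponding partial flag manifold. A
  finite-dimensional $\mathfrak{p}$-module $E$ defines a $\g$-equivariant
  vector bundle $\mathcal{E}$ on $\Omega$. The differential operators
  from $\mathcal{O}_\Omega$ to $\mathcal{E}$ form a bimodule for $U$ and
  the Weyl algebra $\D(\Omega)$. Let $F(E)$ be its localization to the
  skew field of fractions $D$ of $\D(\Omega)$. The functor
  $E \mapsto F(E)$ is exact, $\dim_D F(E) = \dim E$, and
  $F(V \otimes E) = V \otimes F(E)$ for a $\g$-module $V$.

  If $\pair{\xi}{\beta}$ is a positive integer, let $E_\xi$ be the simple
  $\mathfrak{p}$-module of highest weight $\xi - \rho$. It has dimension
  $\pair{\xi}{\beta}$. The center acts on the sections of its bundle, and
  hence on $F(E_\xi)$, by evaluation at $\xi$.

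  For deep $\lambda$ take $F = F(E_{w\lambda})$. By the Clebsch--Gordan
  rule the composition factors of $V_i \otimes E_{w\lambda}$ are the
  $E_{w(\lambda+\nu')}$, with $\nu'$ running through the weights of
  $V_i$. By \eqref{eq:e} the reduction of $e_i$ retains only the factor
  with $\nu' = \nu_i$, which has dimension
  $\pair{\lambda+\nu_i}{\alpha}$. So \eqref{eq:positive} holds on
  generators of $K_0(U_\lambda)$, and both sides are additive.

  In general, take the bimodule $\tilde{F}$ for $\lambda + n\rho$ and put
  $F = e_0(V \otimes \tilde{F})$ with $e$ as in \eqref{eq:shift}. Under
  \eqref{eq:shift} the index $f$ becomes $f(\,\cdot - n\rho)$. Thus
  $c(f)$ decreases by $r(f) n\rho$, and the right hand side of
  \eqref{eq:positive} is unchanged.
\end{proof}

\section{Rigidity of the index polynomials}

Let $H$ be the algebra of differential operators on $\h^*$ with constant
coefficients, modulo those which annihilate $\Delta$. It is graded and
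generated by $H_1 = \h^*$, and its top degree is $N = |R^+|$. The pairing
$(p,f) \mapsto (pf)(0)$ identifies $H$ with the dual of $\Harm$. In this
way $\eu^\xi \in H$ is the evaluation at $\xi$, and the functional $r$
spans $H_N$. Let
\begin{equation}
  C = \textrm{the Zariski closure of }
  \{ s\, \eu^\xi : s \in \CC^\times,\ \xi \in \h^* \} \subset H .
\end{equation}
This cone is defined over $\QQ$ and spans $H$. The points $s\,\eu^\xi$
are exactly its points with non-zero constant term.

If $\g = \bigoplus_j \g_j$ with simple $\g_j$, then $H$ is the tensor
product of the corresponding algebras. Let $\deg_j$ be the degree
derivation of the $j$-th factor and $N_j$ its top degree. In each factor
the pairing $(p,q) \mapsto pq\Delta$ between complementary degrees is
perfect. Hence
\begin{equation}
  \label{eq:deg}
  \deg_j \big|_{H_N} = N_j
  \quad\textrm{and}\quad
  \operatorname{trace}_H (\deg_j) = \tfrac{1}{2} N_j \dim H .
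\end{equation}

\begin{lemma}
  \label{lem:rigid}
  Let $\Phi : H \to H'$ be a linear isomorphism with $\Phi(C) = C'$ and
  $\Phi(H_N) = H'_{N'}$. Then
  $\Phi(\eu^\xi) = s\, \eu^{\phi\xi + \nu}$ for some $s \in \CC^\times$,
  $\nu \in \h'^*$ and a linear isomorphism $\phi : \h^* \to \h'^*$.
\end{lemma}
\begin{proof}
  Let $\s \subset \End(H)$ be the Lie algebra of the group which
  preserves $C$ and $H_N$. It contains the scalars, the $\deg_j$ and the
  multiplications by elements of $\h^*$. We claim that these span $\s$.

  Since $\s$ contains the total degree, it is the sum of the spaces
  $\s_k$ of its elements of degree $k$. For $A \in \s_k$ the vector
  $A\eu^\xi$ is tangent to $C$, so
  \[
    \eu^{-\xi} A \eu^\xi = a(\xi) + v(\xi)
    \quad\textrm{with}\quad
    a(\xi) \in \CC, \quad v(\xi) \in \h^*.
  \]
  Here $a$ and $v$ are homogeneous polynomials of degrees $-k$ and $1-k$.
  Thus $\s_k = 0$ for $k \ge 2$, and $\s_1 = \h^*$.

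  For $k = 0$ the flow of the linear vector field $v$ preserves $\Harm$.
  So it preserves the line $\CC\Delta$, and hence each root hyperplane.
  Every coroot is then an eigenvector of the transpose of $v$, which
  forces $v$ to be a scalar on each $\h_j^*$. Thus $\s_0$ is spanned by
  $1$ and the $\deg_j$.

  For $k = -1$ we can therefore write
  $[A,\xi] = b(\xi) + \sum_j b_j(\xi) \deg_j$. Let $\xi \in \h_i^*$ and
  $\xi' \in \h_j^*$ with $i \ne j$. The identity
  $[[A,\xi],\xi'] = [[A,\xi'],\xi]$ reads $b_j(\xi)\xi' = b_i(\xi')\xi$,
  whence $b_j(\xi) = 0$. So $[A,\xi] = b(\xi) + b_i(\xi)\deg_i$. This
  commutator has trace zero. It also vanishes on $H_N$, because $A$ and
  $\xi$ both do. By \eqref{eq:deg} it is zero. Thus $A$ commutes with all
  multiplications and is the multiplication by $A(1) = 0$. For
  $k \le -2$ induction gives $[A,\h^*] \subset \s_{k+1} = 0$, and again
  $A = 0$. This proves the claim.

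  In particular $[\s,\s] = \h^*$. Hence $\Phi \xi \Phi^{-1} = \phi\xi$
  for a linear isomorphism $\phi$, and
  $\Phi(\eu^\xi) = \eu^{\phi\xi}\Phi(1)$. As $\Phi$ is onto, the point
  $\Phi(1) \in C'$ has a non-zero constant term. So it has the form
  $s\,\eu^\nu$.
\end{proof}

\section{Isomorphism, Morita equivalence and derived equivalence}

By an isomorphism of root systems we mean a linear isomorphism
$\phi : \h^* \to \h'^*$ with $\phi(R) = R'$. It need not preserve the
positive roots.

\begin{theorem}
  \label{thm:main}
  Let $\g$ and $\g'$ be complex semisimple Lie algebras, and let
  $\lambda \in \h^*$ and $\mu \in \h'^*$ be arbitrary. The algebras
  $U_\lambda$ and $U'_\mu$ are
  \begin{enumerate}
  \item[(i)] isomorphic if and only if $\mu = \phi\lambda$ for an
    isomorphism of root systems $\phi$;
  \item[(ii)] Morita equivalent if and only if there is an isomorphism of
    root systems $\phi$ with
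    \begin{equation}
      \label{eq:dirac}
      \mu - \phi\lambda \in P' = H^2(X',\ZZ)
    \end{equation}
    such that, for every integral root $\alpha$ of $\lambda$, the
    integers $\pair{\lambda}{\alpha}$ and $\pair{\mu}{(\phi\alpha)}$ are
    both positive, both zero or both negative;
  \item[(iii)] derived equivalent if and only if there is an isomorphism
    of root systems $\phi$ with \eqref{eq:dirac} which maps the singular
    roots of $\lambda$ onto those of $\mu$.
  \end{enumerate}
  In each case $\g \cong \g'$.
\end{theorem}
\begin{proof}
  \emph{The integrality condition.} The statements are invariant under
  $W$ and $W'$, so we may assume that $\operatorname{Re}\lambda$ and
  $\operatorname{Re}\mu$ lie in the closed positive chambers. Let $T$ be
  a tilting complex over $U_\lambda$ with $\End(T) \cong U'_\mu$, and
  choose $x$, $y$ and $\bT$ as in Theorem~\ref{thm:arcs}. Inverting $t$
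  we obtain a derived equivalence, and an isomorphism
  \[
    \Theta : K_0(\B'_y) \to K_0(\B_x),
    \qquad
    \Theta[\B'_y] = \big[\bT[t^{-1}]\big].
  \]
  The alternating sum of the traces $\Tr$ on the terms of $\bT$ is a
  $\CC[[t]]$-linear trace on $\End(\bT) = \A'_y$. By uniqueness of the
  trace,
  \begin{equation}
    \label{eq:traces}
    \Tr \circ\, \Theta = u \Tr'
  \end{equation}
  with $u \in \Laur$. Here $u \ne 0$, since $\Theta$ is onto.

  Next we show that $\Theta$ multiplies all ranks by the same factor. Let
  $D$ be the skew field of fractions of $\B_x$. Each cohomology group
  $F^i$ of $\bT \otimes D$ is a $(\B'_y,D)$-bimodule of finite dimension
  over $D$. Its $\B'_y$-torsion part is a sub-bimodule. The annihilator
  of this part is the intersection of the annihilators of the vectors of
  a $D$-basis, so it is a non-zero ideal. By Lemma~\ref{lem:simple} the
  torsion part vanishes. Non-zero elements of $\B'_y$ thus act
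  injectively, hence bijectively, and $F^i$ is a vector space over the
  skew field of fractions of $\B'_y$. Therefore an idempotent $k \times
  k$ matrix of rank $l$ over $\B'_y$ cuts out a subspace of dimension
  $l \dim_D F^i$ from $(F^i)^k$. This gives
  \begin{equation}
    \label{eq:ranks}
    \rk \circ\, \Theta = (\rk \bT) \cdot \rk ,
  \end{equation}
  where again the factor is non-zero.

  By Theorem~\ref{thm:index} and \eqref{eq:traces} there is an
  isomorphism $\Psi : \Lambda' \to \Lambda$ with $(\Psi f)(x) = u f(y)$.
  Its transpose $\Phi : H \to H'$ is defined over $\QQ$ and satisfies
  \begin{equation}
    \label{eq:Phi}
    \Phi(\eu^x) = u\, \eu^y .
  \end{equation}
  If $q$ is a homogeneous rational polynomial vanishing on $C'$, then
  $q(\Phi(\eu^\xi))$ vanishes at the generic arc $x$, and hence
  identically. So $\Phi(C) \subset C'$. Equality follows in the same way
  because $y$ is generic. By \eqref{eq:ranks} we have
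  $\Phi(H_N) = H'_{N'}$. Now Lemma~\ref{lem:rigid} gives
  \begin{equation}
    \label{eq:affine}
    (\Psi f)(\xi) = s f(\phi\xi + \nu).
  \end{equation}
  Comparing degrees zero and one in \eqref{eq:Phi} we find
  $y = \phi x + \nu$, and thus $\mu = \phi\lambda + \nu$.

  By \eqref{eq:affine} the map $\Psi$ preserves degrees. So
  Lemma~\ref{lem:lattice} shows that $s = \pm 1$, that the transpose of
  $\phi$ maps $Q'^\vee$ onto $Q^\vee$, and that $\nu \in P'$. In top
  degree we see that $\Delta' \circ \phi$ is a multiple of $\Delta$.
  Hence the transpose of $\phi$ matches the lines spanned by coroots.
  Coroots are primitive vectors of the coroot lattice, so it matches the
  coroots themselves. Thus $\phi$ is an isomorphism of root systems and
  \eqref{eq:dirac} holds.

  \emph{The remaining necessary conditions.} We identify $\h'^*$ with
  $\h^*$ through $\phi$, so that $\mu = \lambda + \nu$. The index of $T$
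  is $\Psi\Delta' = \pm\Delta(\,\cdot+\nu)$.

  In case (i) we have $T = U_\lambda$, which has index $\Delta$. Hence
  $\nu = 0$.

  For the other cases let $\alpha$ be a positive integral root and $F$
  the bimodule of Lemma~\ref{lem:positive}. Then
  $\dim_D F = \pair{\lambda}{\alpha}$, and the Euler characteristic of
  $T \otimes F$ is $\pm\pair{\mu}{\alpha}$. In case (ii) $T$ is a module,
  so its rank is positive and the sign is $+$. As $T$ is a progenerator,
  $T \otimes F$ vanishes if and only if $F$ does. This is the sign
  condition. In case (iii) a singular root of $\lambda$ gives $F = 0$,
  and so it is singular for $\mu$. Exchanging the two algebras shows that
  $\lambda$ and $\mu$ have the same number of singular roots.

  \emph{Sufficiency.} An isomorphism of root systems comes from an
  isomorphism $\g \to \g'$, which induces
  $U_\lambda \cong U'_{\phi\lambda}$. This proves (i). For (ii) and (iii)
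  we may now assume that $\g = \g'$ and $\phi = \mathrm{id}$, so that
  $\lambda$ and $\mu = \lambda+\nu$ have the same singular roots.

  Choose an $\mathbb{R}$-linear projection $\CC \to \mathbb{R}$ which
  annihilates none of the non-zero numbers $\pair{\lambda}{\alpha}$, and
  let $a$ be the resulting real part of $\lambda$. Acting by $W$ on both
  weights we may assume that $a$ lies in the closed positive chamber.
  Then $\lambda$ is dominant, and its singular roots are spanned by
  simple roots. Let $\pi : X \to Y$ be the corresponding projection to a
  partial flag manifold, and let $\omega$ be the sum of the fundamental
  weights of the other simple roots. Both $\LL_\nu$ and $\LL_\omega$ are
  pulled back from $Y$, the latter from a very ample bundle.

  For $k \ge 0$ the highest weight of $L(k\omega)$ is isolated at
  $\lambda$. Indeed, if a weight $\nu'$ satisfies
  $|a+\nu'| = |a+k\omega|$, then both inequalities
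  $(a,\nu') \le (a,k\omega)$ and $|\nu'| \le |k\omega|$ are equalities.
  By the first, $k\omega - \nu'$ is a sum of singular roots and hence
  orthogonal to $\omega$. The second then gives $\nu' = k\omega$.

  Let $\M$ be a complex of quasi-coherent $\D_\lambda$-modules. By
  Lemma~\ref{lem:idempotent}, $R\Gamma(\LL_{k\omega}\otimes\M)$ is a
  summand of $L(k\omega) \otimes R\Gamma(\M)$. Any $\dim Y + 1$
  consecutive powers of a very ample bundle generate the derived category
  of $Y$ \cite{Orl}. So $R\Gamma(\M) = 0$ if and only if $R\pi_*\M = 0$,
  and in this case $R\Gamma(\LL_\nu\otimes\M) = 0$. Conversely, suppose
  that $R\Gamma(\LL_\nu\otimes\M) = 0$. The real part $a+\nu$ of $\mu$
  vanishes exactly on the singular coroots if the projection
  $\CC \to \mathbb{R}$ is chosen to avoid the non-zero
  $\pair{\mu}{\alpha}$ as well, which we assume. The same argument,
  applied in a closed chamber containing $a+\nu$, gives
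  $R\Gamma(\LL_{\nu+\eta}\otimes\M) = 0$ for all $\eta \in P$ in the
  facet of $a+\nu$. This facet is an open cone in
  $\operatorname{Pic}(Y)\otimes\mathbb{R}$, so it contains
  $\eta_0 + k\omega$ for some $\eta_0 \in P$ and all
  $0 \le k \le \dim Y$. Hence $R\pi_*\M = 0$ again.

  Thus the compact objects $\D_\lambda$ and
  $\D_\lambda\otimes\LL_{-\nu}$ have the same right orthogonal. By
  \cite{Nee} they generate the same thick subcategory. By (c) they have
  no higher self-extensions, and their endomorphism algebras are opposite
  to $U_\lambda$ and $U_\mu$. This proves (iii).

  In case (ii) $\mu$ is dominant too, so both objects are projective by
  (c). The quotient of either one by the sum of all images of the other
  receives no non-zero map from the other. It therefore receives none
  from the first, and vanishes. So each object is a summand of a finite
  sum of copies of the other, and their endomorphism algebras are Morita
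  equivalent.
\end{proof}

\begin{remark}
  The new content of the theorem is the necessity. The equivalences in
  (ii) are the classical translation functors \cite{BG}. Our argument for
  their existence and for (iii) follows \cite{BB83}, see also \cite{BK}.
  For regular parameters (ii) and (iii) both reduce to \eqref{eq:dirac},
  since the signs can be adjusted by reflections in integral roots. This
  is the non-formal counterpart of the relation
  $c(\star') = c(\star) + 2\pi\mathrm{i}\, c_1(L)$ of \cite{BW02,Wal}.
  For singular parameters the two notions differ. For example, for
  $\mathfrak{sl}_4$ with fundamental weights $\omega_i$, the parameters
  $\omega_2+\omega_3$ and $\omega_1+\omega_3$ give algebras which are
  derived equivalent but not Morita equivalent.
\end{remark}

\section{The case of rational Cherednik algebras}

Let $n \ge 2$, let $\h$ now be the reflection representation of $S_n$,
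and let $\omega$ be the symplectic form of $V = \h \oplus \h^*$. For a
transposition $\sigma$ put $\omega_\sigma(u,v) = \omega(u, v-\sigma v)$.
The rational Cherednik algebra $\mathsf{H}_c$ is the quotient of
$T(V) \rtimes S_n$ by
\begin{equation}
  \label{eq:cherednik}
  [u,v] = \omega(u,v) - c \sum\nolimits_\sigma \omega_\sigma(u,v)\,\sigma .
\end{equation}
We quote the following facts from \cite{EG,BEG04}. The algebra is prime
and Noetherian, with associated graded algebra $S(V) \rtimes S_n$, and
$\mathsf{H}_c \cong \mathsf{H}_{-c}$. The modules induced from the simple
$S_n$-modules $\tau$ generate $K_0(\mathsf{H}_c)$ and have Goldie rank
$\dim\tau$. For transcendental $c$ the quotient
$\mathsf{H}_c/[\mathsf{H}_c,\mathsf{H}_c]$ is one-dimensional. Finally,
let $c = m/n$ with $m > 0$ prime to $n$. By \cite{BEG03b} the simple
quotient $L_m$ of the Dunkl representation $\CC[\h]$ is
finite-dimensional, with character $w \mapsto m^{\ell(w)-1}$, where
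$\ell(w)$ is the number of cycles of $w$.

\begin{lemma}
  \label{lem:chered}
  Every deformation of $\mathsf{H}_c$ over $\CC[[t]]$ is the completion
  of $\mathsf{H}_y$ for some $y \in c + t\,\CC[[t]]$.
\end{lemma}
\begin{proof}
  Consider the complex $\Hom_{S_n}(\bigwedge^\bullet V,\mathsf{H}_c)$
  with $d\psi = \sum_a v^a \wedge [v_a,\psi]$, where $v_a$ and $v^a$ are
  dual bases. Lift $S_n$ to the deformation, and lift $V$ equivariantly.
  Suppose that \eqref{eq:cherednik} holds modulo $t^k$ with a polynomial
  $y$ in place of $c$. By the Jacobi identity the error in order $t^k$ is
  a $2$-cocycle, and changing the lift of $V$ in order $t^k$ changes it
  by an arbitrary coboundary. So it suffices to show that the second
  cohomology is spanned by $\sum_\sigma \omega_\sigma \sigma$.

  Filter the complex by polynomial degree. On the coefficient of
  $w \in S_n$ the leading part of $d$ is the Koszul differential of the
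  subspace $(1-w)V$. In degrees at most three its cohomology therefore
  comes only from $w = 1$ and from the transpositions. It consists of the
  invariants in
  \[
    \textstyle
    \big(\bigwedge V^* \otimes S(V)\big)
    \oplus \bigoplus_\sigma
    \big(\bigwedge (V^\sigma)^* \otimes S(V^\sigma)\big)\,
    \omega_\sigma \sigma .
  \]
  For $v \in V$ and a polynomial $f$, the leading part of $[v,f]$ is the
  Poisson bracket $\{v,f\}$ plus multiples of transpositions. If
  $v \in V^\sigma$ and $f \in S(V^\sigma)$, then $\sigma$ is not among
  them. On the summand of $\sigma$ only the $v_a \in V^\sigma$
  contribute, because of the factor $\omega_\sigma$. Hence the next
  differential of the spectral sequence is triangular, and its diagonal
  entries are the Poisson differentials of the symplectic spaces $V$ and
  $V^\sigma$. By the polynomial Poincar\'e lemma only the invariant
  combination of the $\omega_\sigma\sigma$ can survive in degree two.
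\end{proof}

\begin{theorem}
  \label{thm:chered}
  Let $c, c' \in \CC$ be arbitrary. Then
  $\mathsf{H}_c \cong \mathsf{H}_{c'}$ if and only if $c' = \pm c$. If
  $\mathsf{H}_c$ and $\mathsf{H}_{c'}$ are Morita equivalent, then
  $c' \in \pm c + \ZZ$.
\end{theorem}
\begin{proof}
  First regard $z = nc$ as an indeterminate. Over $\QQ(z)$ the class of
  $1$ spans the quotient by commutators, since a relation
  $1 \in [\mathsf{H},\mathsf{H}]$ would specialize to almost all $L_m$.
  Let $\Tr$ be the trace with $\Tr 1 = z^{n-1}$. For each element its
  value at $z = m$ is the trace on $L_m$, for almost all $m$ prime to
  $n$. A word in roots, in $n$ times coroots and in elements of $S_n$
  preserves a lattice in $L_m$, by the formula for the Dunkl operators.
  So its trace is a rational function with integer values at infinitely
  many integers, that is, a polynomial. Thus $\Tr$ is defined over
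  $\QQ[z]$, and it extends to all the deformations of
  Lemma~\ref{lem:chered}.

  We have $\Tr w = z^{\ell(w)-1}$. So the module induced from $\tau$ has
  trace $s_\tau(1^z)/z$, where $s_\tau(1^z)$ is the Schur function
  evaluated at $z$ ones. Its coefficient of $z^{n-1}$ is $\dim\tau/n!$,
  which is proportional to the Goldie rank. Let $\Lambda$ now denote the
  group generated by these polynomials. It is also generated by the
  $m_\tau(1^z)/z$ for the monomial symmetric functions $m_\tau$. Among
  these are the constant $1$ and
  \begin{equation}
    \label{eq:binomial}
    f_1 = \frac{1}{n}\binom{z-1}{n-1},
    \qquad
    f_2 = \binom{z-1}{n-2}.
  \end{equation}
  All except $f_1$ and $f_2$ have degree less than $n-2$, and every
  degree below $n$ occurs.

  Given a Morita equivalence, deform it along $x = c + t$ by
  Lemma~\ref{lem:tilting}. By Lemma~\ref{lem:chered} the second algebra
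  becomes the completion of $\mathsf{H}_y$ with $y(0) = c'$. Its trace
  induces a trace on the completion of $\mathsf{H}_x$, which is a
  multiple of $\Tr$ because $x$ is transcendental. Hence the groups
  $\Lambda(ny)$ and $\Lambda(nx)$ agree up to a factor in
  $\Laur^\times$. In particular $y$ is not constant. We obtain an
  automorphism $\Psi$ of $\Lambda$ with $(\Psi f)(nx) = u f(ny)$, and it
  preserves the coefficient of $z^{n-1}$ since Goldie ranks are Morita
  invariant. Lemma~\ref{lem:rigid} and the argument after \eqref{eq:Phi}
  apply verbatim to $\Delta = z^{n-1}$. They give
  \[
    (\Psi f)(z) = s f(az+b)
    \quad\textrm{and}\quad
    nc' = a\,nc + b .
  \]
  Looking at the leading coefficients in degrees zero and one we find
  $s, a \in \{\pm 1\}$. As $\Lambda$ is invariant under $z \mapsto -z$,
  it is invariant under translation by $b$. The polynomial
  $f_1(z+b) - f_1(z)$ has degree at most $n-2$, and its coefficient of
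  $z^{n-2}$ is $b/n$ times that of $f_2$. Thus $b/n \in \ZZ$. For an
  isomorphism, $\Psi$ also fixes the trace $z^{n-1}$ of the free module,
  whence $b = 0$.
\end{proof}

\begin{remark}
  For transcendental $c$ this is the theorem of \cite{BEG04}, where the
  same lattice of traces is used. The condition $c' \in \pm c + \ZZ$ is
  sufficient for Morita equivalence unless $c$ is a non-integral rational
  number with denominator at most $n$ \cite{BEG03a}. For these remaining
  values we have only proved its necessity.
\end{remark}

\section{Conclusion and further questions}

Dirac's condition for the algebras $U_\lambda$ thus does not depend on a
classical limit of the bimodule. It follows from two properties of the
family: it contains all deformations of its members, and the indices of
projective modules determine an integral affine structure on the space of
parameters. This suggests the following questions.
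\begin{enumerate}
\item For the exceptional rational parameters in Section~7 one expects a
  sign condition as in Theorem~\ref{thm:main}(ii). Is there an analog of
  Lemma~\ref{lem:positive} which gives it?
\item Finite $W$-algebras and quantized quiver varieties have several
  traces. The cone $C$ is then replaced by a subvariety of a
  Grassmannian. Does Lemma~\ref{lem:rigid} extend to this situation?
\item A real form of $\g$ makes $U_\lambda$ a $^*$-algebra for suitable
  $\lambda$. Which of the equivalences of Theorem~\ref{thm:main} carry
  positive Hermitian metrics, like the formal ones constructed in
  \cite{BW00,Wal}?
\end{enumerate}

\end{document}
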